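\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\one{\mathbf 1}
\newcommand\di{\,\mathrm d}
\newcommand\e{\mathrm e}
\newcommand\eps{\varepsilon}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\scal}[1]{\langle #1 \rangle}
\newcommand{\set}[1]{\left\{ #1 \right\}}
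\newcommand{\pa}[1]{\left( #1 \right)}
\newcommand{\qtx}[1]{\quad\text{#1}\quad}

\begin{document}

\title[The $\omega^4$ law for pinned elastic media]{Local Wegner estimates and the $\omega^4$ law for the density of states of pinned elastic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 82B44; Secondary 47B80, 60G15, 82D30}

\begin{abstract}
We prove a local Wegner estimate for the Hessian at the ground state of an elastic medium pinned by a periodic Gaussian potential, such as the lattice Fukuyama--Lee--Rice model. The Wegner constant vanishes like $E^{3/2}$ at the bottom of the spectrum, and we prove a matching lower bound. As a consequence, the density of vibrational modes at low frequency $\omega$ is of exact order $\omega^4$, uniformly in the volume, in every dimension and at every strength of the disorder. This is the law predicted by Fogler and by Gurarie and Chalker.
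\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the low frequency behavior of the density of states for the small vibrations of a pinned elastic medium about its ground state. These vibrations are governed by a random Schr\"odinger operator whose potential is produced by a nonconvex minimization problem. We prove a Wegner estimate for this operator, find the exact rate at which its constant vanishes at the bottom of the spectrum, and deduce the $\omega^4$ law.

The medium is described by a displacement $u\in\R^\Lambda$ on the discrete torus $\Lambda=(\Z/L\Z)^d$, with energy
\beq\label{energy}
\cE(u):=\tfrac12\norm{\nabla u}^2+\sum_{x\in\Lambda}V_x(u_x).
\eeq
Here $\norm{\nabla u}^2$ is the sum of $(u_x-u_y)^2$ over the edges of $\Lambda$, and
\beq\label{V}
V_x(s):=\sum_{k\ge1}\sigma_k\pa{\alpha_{x,k}\cos ks+\beta_{x,k}\sin ks},
\eeq
with independent standard Gaussian variables $\alpha_{x,k},\beta_{x,k}$. When only the first harmonic is present, this is the lattice version, with Gaussian disorder, of the Fukuyama--Lee--Rice model of a pinned charge density wave \cite{FL,LR}. If $u$ is the minimizer of $\cE$, the squared frequencies $E=\omega^2$ of the normal modes are the eigenvalues of the Hessian
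\beq\label{H}
H:=-\Delta+q \qtx{on} \ell^2(\Lambda), \qtx{where} q_x:=V_x''(u_x).
\eeq

The density $D(\omega)$ of modes at small $\omega$ has long been debated in the physics literature. The replica variational method leads to $\omega^2$ \cite{GL}. Building on work of Aleiner and Ruzin \cite{AR}, Fogler \cite{F} and Gurarie and Chalker \cite{GC} argued that the correct law is
\beq\label{law}
D(\omega)\asymp\omega^4 .
\eeq
The mechanism goes back to the soft potential model of glasses \cite{IKP}. Along a soft direction the energy looks like $at^2+bt^3+t^4$. Critical points are weighted by $a\di a\di b$, and a global minimum requires $b^2\lesssim a$. This gives the density $a^{3/2}\di a$, that is, $\omega^4\di\omega$. The same exponent is observed in simulations of many glassy systems; see the review \cite{LB}.

This reasoning concerns one degree of freedom. It takes for granted that soft modes are localized and that the rest of the system responds smoothly to them. To our knowledge, neither inequality in \eqref{law} has been proved uniformly in the volume, even for $d=1$ or at strong disorder. The closest results we know of are the hyperbolicity of minimizers in one dimension \cite{EKMS}, the counting of critical points of elastic manifolds by the Kac--Rice formula \cite{FLRT,BBM}, and the replica computation of the Hessian at the ground state when $u_x$ has infinitely many components \cite{FLD}. The usual theory of random Schr\"odinger operators does not apply directly, since every $q_x$ depends on the disorder in the whole sample and we have no mixing estimate for these variables.

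Our starting point is an idea of Combes, Germinet and Klein \cite{CGK1,CGK2}. For Anderson Hamiltonians they obtain Wegner estimates \cite{W} whose constant is small at low energy. They first insert in the local trace at a site a low energy cutoff, built from the operator in which the coupling at that site is lowered to the bottom of its range. The cutoff does not depend on the coupling, so it survives spectral averaging, and its expectation is then bounded by a tail estimate.

We show that this scheme can be carried out for \eqref{H}. In suitable coordinates, raising $q_x$ does not change the ground state. Thus $q_x$, given the other coordinates, ranges over a half line, whose endpoint plays the role of the lowered coupling. The trace inequality of \cite{CGK2} is replaced by an inequality for the landscape function of \cite{FM,FMT}, and the Lifshitz tail by a power law tail, which makes the heuristic above rigorous. The localization needed for this tail comes from one more average over $q_x$ against a factor independent of it.

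Theorem~\ref{thm} contains this localization estimate, the local Wegner estimate, and the matching lower bound. The law \eqref{law} is Corollary~\ref{cor}.

\section{Results}

We write $x\sim y$ for nearest neighbors, and $\Delta u(x)=\sum_{y\sim x}(u_y-u_x)$. The distance from $x$ to $0$ in the maximum norm of the torus is $\abs x$, and
\beq
\scal x:=1+\abs x,\qquad B_\rho:=\set{x\in\Lambda;\ \abs x\le\rho}.
\eeq
The characteristic function of a set $A$ is $\chi_A$, and $\one$ is the constant function $1$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $d$ and $\set{\sigma_k}$, and may change from line to line.

\begin{definition}\label{def}
A pinned elastic medium is a random energy as in \eqref{energy}--\eqref{V}, with $d\ge1$, such that
\beq
\sigma_1>0 \qtx{and} m_n:=\sum_{k\ge1}k^n\sigma_k^2<\infty \qtx{for all} n\in\N .
\eeq
\end{definition}

The energy is invariant under $u\mapsto u+2\pi\one$, so we regard $u$ as an element of $\R^\Lambda/2\pi\Z\one$. By Lemma~\ref{lemKR} below the minimizer is then unique with probability one, and $H>0$. The law of $H$ is invariant under translations of the torus.

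Let $p_1$ and $p_2$ be the centered Gaussian densities with variances $m_2$ and $m_4$. They are the densities of $V_x'(s)$ and $V_x''(s)$ for fixed $s$. We set
\beq\label{mu}
\mu:=\frac{\int_{-2d}^\infty s\,p_2(s)\di s}{\int_{-2d}^\infty p_2(s)\di s}>0 .
\eeq

\begin{theorem}\label{thm}
Let $H$ be the Hessian at the ground state of a pinned elastic medium. There are positive constants $C,c,E_0,L_0$, depending only on $d$ and $\set{\sigma_k}$, such that the following holds for all $L\ge L_0$ and $x,y\in\Lambda$.
\begin{enumerate}[(i)]
\item The entries of $H^{-1}$ are positive, and
\beq\label{decay}
\E\set{H^{-1}(x,y)}\le(-\Delta+\mu)^{-1}(x,y)\le C\e^{-c\abs{x-y}}.
\eeq
\item For all $E\in]0,1]$ and all intervals $I\subset[0,E]$ we have the local Wegner estimate
\beq\label{upper}
\E\scal{\delta_x,\chi_I(H)\delta_x}\le CE^{\frac32}\abs I .
\eeq
\item For all intervals $I\subset[0,E_0]$ we have
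\beq\label{lower}
\E\scal{\delta_x,\chi_I(H)\delta_x}\ge c\int_IE^{\frac32}\di E .
\eeq
\end{enumerate}
\end{theorem}

Part (i) says that the linear response of the ground state is screened, however weak the disorder and however large the dimension. Part (iii) shows that there is nevertheless no gap in the spectrum. The soft modes are unlike sound waves: by Lemmas~\ref{lemcut} and \ref{lemtail}, each mode below $E$ has half of its mass on a common set whose expected size is at most a constant times the expected number of these modes.

Let $N_\Lambda(I):=\abs\Lambda^{-1}\E\set{\tr\chi_I(H)}$ be the density of states measure. These measures are tight, since $\abs{q_x}\le\norm{V_x''}_\infty$, and the bounds \eqref{upper} and \eqref{lower} pass to weak limits. If $n(E)$ is the density of such a measure, the density of modes in the frequency variable is $D(\omega)=2\omega\,n(\omega^2)$. We obtain the following.

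\begin{corollary}\label{cor}
Let $N$ be one of the measures $N_\Lambda$ with $L\ge L_0$, or a weak limit point of them as $L\to\infty$. Then $N$ is absolutely continuous on $[0,E_0[$, and
\beq
c\,\omega^4\le D(\omega)\le C\omega^4 \qtx{for a.e.} \omega\in[0,\sqrt{E_0}[ .
\eeq
\end{corollary}

The proof uses that $u_x$ is a scalar and that $V_x$ is Gaussian and periodic. We make no claim about structural glasses, or about the existence of a limit for $\omega^{-4}D(\omega)$.

\section{Proof of the estimates}

\subsection{Deterministic facts}

Let $H=-\Delta+q$ with $q\in\R^\Lambda$ arbitrary, and let $H_{\Lambda'}$ be its principal submatrix on $\Lambda'\subset\Lambda$. If $H_{\Lambda'}>0$, an expansion in the off-diagonal part shows that $H_{\Lambda'}^{-1}$ has nonnegative entries, which decrease when $q$ increases or $\Lambda'$ shrinks. They are positive if $\Lambda'$ is connected.

Set $H^\circ:=H_{\Lambda\setminus\set0}$ and suppose $H^\circ>0$. We define $\psi\in\R^\Lambda$ and $a\in\R$ by
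\beq\label{psi}
\psi_0=1 \qtx{and} H\psi=a\delta_0 .
\eeq
The function $\psi$ is positive and does not depend on $q_0$, and
\beq\label{a}
a=2d+q_0-\sum_{y\sim0}\psi_y=\scal{\psi,H\psi}=\min_{g_0=1}\scal{g,Hg}=\frac{\det H}{\det H^\circ}.
\eeq
Thus $H>0$ if and only if $a>0$. In that case $H^{-1}=(H^\circ)^{-1}+a^{-1}\psi\otimes\psi$, so the landscape function $w:=H^{-1}\one$ satisfies
\beq\label{wpsi}
w_0=a^{-1}\norm\psi_1 \qtx{and} w_x\ge w_0\psi_x .
\eeq

Let $\psi^\circ$ be the restriction of $\psi$ to $\Lambda\setminus\set0$. By the Schur complement formula, $E\notin\sigma(H^\circ)$ is an eigenvalue of $H$ for exactly one value of $q_0$, namely the one for which $a$ equals
\beq\label{aE}
a(E):=E\norm\psi_2^2+E^2\scal{\psi^\circ,(H^\circ-E)^{-1}\psi^\circ}.
\eeq
An eigenvalue with normalized eigenvector $\varphi$ has derivative $\varphi_0^2$ with respect to $q_0$. A change of variables therefore gives the rank one spectral averaging identity: if only $q_0$ is varied, then for Borel $F\ge0$
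\beq\label{sa}
\int_\R F(a)\scal{\delta_0,\chi_I(H)\delta_0}\di q_0=\int_IF(a(E))\di E .
\eeq

The next lemma lets us insert a cutoff in the trace.

\begin{lemma}\label{lemcut}
Let $H>0$. A normalized eigenvector with eigenvalue at most $E$ has at least half of its mass on $\set{x;\ w_x\ge\frac1{2E}}$. Hence, for $I\subset[0,E]$,
\beq\label{cut}
\tr\chi_I(H)\le2\sum_{x\in\Lambda}\scal{\delta_x,\chi_I(H)\delta_x}\chi_{\set{w_x\ge\frac1{2E}}}.
\eeq
\end{lemma}

\begin{proof}
Since $Hw=\one$, we have the identity (cf.\ \cite{FMT})
\[
\scal{\varphi,H\varphi}=\sum_x\frac{\varphi_x^2}{w_x}+\sum_{\text{edges }\set{x,y}}w_xw_y\pa{\frac{\varphi_x}{w_x}-\frac{\varphi_y}{w_y}}^2 .
\]
Thus $\sum_x\varphi_x^2/w_x\le E$, and Chebyshev's inequality applies.
\end{proof}

\subsection{The law of the ground state}

For fixed $s$, Gaussian regression gives
\beq\label{regression}
V_x(s+v)-V_x(s)=V_x'(s)\,r_1(v)+V_x''(s)\,r_2(v)+Z_x(v),
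\eeq
where
\beq
r_1(v):=\frac1{m_2}\sum_kk\sigma_k^2\sin kv,\qquad r_2(v):=\frac1{m_4}\sum_kk^2\sigma_k^2(1-\cos kv).
\eeq
Here $V_x'(s)$, $V_x''(s)$ and $Z_x$ are independent. The process $Z_x$ is centered Gaussian, smooth and $2\pi$-periodic, its law does not depend on $s$, and $Z_x(0)=Z_x'(0)=Z_x''(0)=0$. (It vanishes if there is only one harmonic.) Since $\sigma_1>0$, there is a constant $A\ge1$ with
\beq\label{r2}
A^{-1}v^2\le r_2(v)<\tfrac12v^2 \qtx{for} 0<\abs v\le\pi .
\eeq

At a critical point $u$ of $\cE$ we have $V_x'(u_x)=f_x:=\Delta u(x)$. We take $s=u_x$ in \eqref{regression}, and describe the critical point together with the disorder by the coordinates $(u,q,Z)$. We write
\beq\label{U}
U_x:=f_xr_1+q_xr_2+Z_x,\qtx{so}U_x'''(0)=-\gamma f_x+Z_x'''(0),\quad\gamma:=\frac{m_4}{m_2}.
\eeq
In these coordinates
\beq\label{Q}
Q(v):=\cE(u+v)-\cE(u)=\tfrac12\norm{\nabla v}^2+\sum_x\pa{U_x(v_x)-f_xv_x}.
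\eeq
Let $\cG$ be the set of $(u,q,Z)$ such that $H>0$ and $Q(v)>0$ for all $v\notin2\pi\Z\one$. Because $r_2\ge0$, \emph{the function $\chi_\cG$ is nondecreasing in each $q_x$.}

\begin{lemma}\label{lemKR}
With probability one $\cE$ has a unique minimizer, at which $H>0$. The law of its coordinates is
\beq\label{KR}
\chi_\cG\,\det H\,\prod_{x\in\Lambda}p_1(f_x)\,p_2(q_x)\di u\di q\;\P(\mathrm dZ).
\eeq
\end{lemma}

\begin{proof}
This is the Kac--Rice formula \cite[Chapter~6]{AW}, which can be checked directly here. Fix the harmonics $k\ge2$. The equations $V_x'(u_x)=\Delta u(x)$ and $V_x''(u_x)=q_x$ determine the first harmonics as a smooth function of $(u,q)$. In the basis $\sin(\cdot-u_x)$, $\cos(\cdot-u_x)$, the differential of this function is block triangular, with diagonal blocks $-H$ and $-1$. Its Jacobian is therefore $\abs{\det H}$.

By Sard's theorem, almost surely all critical points are nondegenerate. We apply the area formula, average over the other harmonics, and use \eqref{regression}. This shows that the expected number of critical points with coordinates in a Borel set is given by \eqref{KR}, with $\abs{\det H}$ in place of $\chi_\cG\det H$.

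It remains to prove uniqueness. The number $\min\cE$ is concave in the variables $\alpha_{x,1},\beta_{x,1}$, hence almost surely differentiable in them. Its gradient determines $\cos u_x$ and $\sin u_x$, so two minimizers differ by $2\pi n$ with $n\in\Z^\Lambda$. If $n$ is not constant, the equation $\cE(u+2\pi n)=\cE(u)$ confines $u$ to a hyperplane. By the formula just proved, almost surely no critical point lies on one of these countably many hyperplanes.
\end{proof}

The same proof gives the Kac--Rice formula in two other situations. If $u$ is prescribed at some sites, we use the coordinates at the other sites and the corresponding principal submatrix of $H$. If $V_x$ is replaced by $0$ on a box $B$, critical points are harmonic in $B$. We then use the coordinates outside $B$, and Lemma~\ref{lemKR} holds with $q=0$ on $B$ and with $\det H$ replaced by $\det H/\det(-\Delta)_B$.

\subsection{Averaging over one site}

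If $\Phi\ge0$ is nondecreasing on $\R$, then
\beq\label{mono}
\Phi(s)p_2(s)\le\frac C\delta\int_s^{s+\delta}\Phi(s')p_2(s')\di s' \qtx{for} 0<\delta\le\frac1{1+\abs s}.
\eeq
Monotonicity also has the following consequence.

\begin{lemma}\label{lemmass}
Let $\emptyset\ne\Lambda''\subset\Lambda'\subset\Lambda$, and extend $q\in\R^{\Lambda''}$ by zero. Consider the measure
\[
\mathrm d\nu=\Phi(q)\det H_{\Lambda'}\prod_{y\in\Lambda''}p_2(q_y)\di q,
\]
where $\Phi\ge0$ is bounded, is nondecreasing in each variable, and vanishes unless $H_{\Lambda'}>0$. Then, with $\abs\nu$ its total mass,
\beq
\int H_{\Lambda'}^{-1}(x,y)\di\nu\le\abs\nu\,(-\Delta+\mu\chi_{\Lambda''})_{\Lambda'}^{-1}(x,y)\qtx{for}x,y\in\Lambda'.
\eeq
\end{lemma}

\begin{proof}
Fix $x$, and let $g(y)$ be the left hand side. It is finite, because the cofactor $\det H_{\Lambda'}\cdot H_{\Lambda'}^{-1}(x,y)$ is a polynomial in $q$. This cofactor does not depend on $q_y$.

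Let $y\in\Lambda''$, and consider a line in the direction $q_y$ on which $\Phi$ is not identically zero. On this line the cofactor is a nonnegative constant, while $\Phi$ is nondecreasing and vanishes for $q_y\le-2d$. Chebyshev's correlation inequality on $]-2d,\infty[$ gives $\int q_y\Phi\,p_2\di q_y\ge\mu\int\Phi\,p_2\di q_y$. Hence
\[
\int q_yH_{\Lambda'}^{-1}(x,y)\di\nu\ge\mu\,g(y).
\]
Integrating the identity $H_{\Lambda'}H_{\Lambda'}^{-1}\delta_x=\delta_x$, we get $(-\Delta+\mu\chi_{\Lambda''})_{\Lambda'}\,g\le\abs\nu\delta_x$. The inverse of this matrix has nonnegative entries, and the lemma follows.
\end{proof}

\subsection{The tail of the landscape function}

The third derivative of $Q$ at $0$ in the direction $\psi$ is
\beq\label{b}
b:=\sum_xU_x'''(0)\psi_x^3=\sum_x\pa{-\gamma\Delta u(x)+Z_x'''(0)}\psi_x^3 .
\eeq
Since $\psi$ depends only on $q$, the quantity $b$ is affine in $u$, with
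\beq\label{slope}
\frac{\partial b}{\partial u_x}=-\gamma\,\Delta(\psi^3)(x).
\eeq
Let $M_x:=\|U_x^{(4)}\|_\infty=\|V_x^{(4)}\|_\infty$ and $M:=\sum_xM_x\psi_x^4$. On $\cG$ we have $0\le Q(t\psi)\le\frac a2t^2+\frac b6t^3+\frac M{24}t^4$ for all $t\in\R$, and hence
\beq\label{disc}
b^2\le3aM .
\eeq

\begin{lemma}\label{lemtail}
For $L$ large and all $E>0$ we have $\P\set{w_0\ge E^{-1}}\le CE^{\frac52}$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a peak.} Suppose $w_0\ge E^{-1}$, and let $y$ maximize $w_y\scal y^{-d}$. Then $w_y\ge E^{-1}\scal y^d$, and $w_x\le w_y\scal{x-y}^d$ for all $x$. By \eqref{wpsi} and translation invariance,
\[
\P\set{w_0\ge E^{-1}}\le\sum_y\P\set{\mathcal P(E\scal y^{-d})},
\]
where
\beq
\mathcal P(E):=\set{a\le E\norm\psi_1\ \text{ and }\ \psi_x\le\scal x^d\text{ for all }x}.
\eeq
It therefore suffices to prove $\P\set{\mathcal P(E)}\le CE^{5/2}$.

\emph{Step 2: the outer coordinates.} Fix a neighbor $j$ of $0$. Let $S$ consist of $0$, $j$ and their neighbors, and set $T:=S\setminus\set{0,j}$ and $\Lambda':=\Lambda\setminus S$. We write $s$ and $u'$ for the restrictions of $u$ to $T$ and $\Lambda'$, and call $(s,u',q_{\Lambda'},Z_{\Lambda'})$ the outer coordinates. They determine $U_x$ for $x\in\Lambda'$.

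Let $\bar u$ be the extension of $(s,u')$ that is harmonic at $0$ and $j$, and set
\[
\cE'(s,u'):=\tfrac12\norm{\nabla\bar u}^2+\sum_{x\in\Lambda'}V_x(u_x),
\]
so that
\beq\label{split}
\cE(u)=\cE'(s,u')+\tfrac12\norm{\nabla(u-\bar u)}^2+\sum_{x\in S}V_x(u_x).
\eeq
Let $\cL$ be the lattice of those $n\in\Z^T$ whose harmonic extension to $\set{0,j}$ is integer valued. It contains $\one$ and $(4d^2-1)\Z^T$. If we add $2\pi$ times such an extension to $u$ on $S$, the last two terms in \eqref{split} do not change. Hence $\cG\subset\cG'$, where $\cG'$ is the set on which $H_{\Lambda'}>0$ and $(s,u')$ is the unique minimizer, modulo $2\pi\Z\one$, of $\cE'$ on $(s+2\pi\cL)\times\R^{\Lambda'}$. The function $\chi_{\cG'}$ depends only on the outer coordinates and is nondecreasing in $q_{\Lambda'}$.

On the outer coordinates, with $s$ in a fundamental domain for $2\pi\Z\one$, we define
\[
\mathrm d\nu':=\chi_{\cG'}\det H_{\Lambda'}\prod_{x\in\Lambda'}p_1(f_x)p_2(q_x)\di s\di u'\di q_{\Lambda'}\,\P(\mathrm dZ_{\Lambda'}).
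\]
For fixed $s$, the Kac--Rice formula identifies this measure with the law of $\set{V_x}_{x\in\Lambda'}$ and of the minimizer, restricted to the event that the minimizer is unique and equals $s$ on $T$. These events are disjoint for distinct points of $(s+2\pi\cL)/2\pi\Z\one$. Since $\R^T/2\pi\cL$ has finite volume, we conclude that
\beq\label{nuprime}
\abs{\nu'}\le C \qtx{and} \int M_x^6\di\nu'\le C\qtx{for}x\in\Lambda'.
\eeq

Let $\theta_x$ be the sum of $H_{\Lambda'}^{-1}(x,y)$ over the sites $y\in\Lambda'$ adjacent to $S$. We apply Lemma~\ref{lemmass} for each $s$, with $\Lambda''=\Lambda'$, after integrating out $u'$ and $Z_{\Lambda'}$. This gives $\int\theta_x\di\nu'\le C\e^{-c\abs x}$. Set
\[
\Xi:=1+\sum_{x\in\Lambda'}(1+M_x)\scal x^{3d}\min\{\theta_x,\scal x^d\}.
\]
We have $\min\{\theta_x,\scal x^d\}^6\le\scal x^{5d}\theta_x$. The inequalities of Minkowski and H\"older, with \eqref{nuprime}, now yield
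\beq\label{Xi}
\int\Xi^3\di\nu'\le C .
\eeq

On $\mathcal P(E)$ the function $\psi$ is bounded by $C$ on $S$, and $H\psi=0$ on $\Lambda'$. Thus $\psi_x\le C\min\{\theta_x,\scal x^d\}$ on $\Lambda'$. With $\zeta:=\sum_{x\in S}\|Z_x^{(4)}\|_\infty$, it follows that
\beq\label{aM}
a\le CE\,\Xi \qtx{and} M\le C\,\Xi\,(1+\abs{f_S})(1+\abs{q_S}+\zeta).
\eeq

\emph{Step 3: integration over $u_0$, $u_j$ and $Z_S$.} Fix the outer coordinates and $q_S$. Set $g:=\psi^3$ and $\kappa:=(\Delta g(0),\Delta g(j))\in\R^2$. By \eqref{slope}, $b$ is an affine function of $(u_0,u_j)$ with gradient $-\gamma\kappa$. The map $(u_0,u_j)\mapsto(f_0,f_j)$ is affine, with a fixed invertible linear part. Hence the set where $\abs{f_S}\le k$ and $\abs b\le\delta$ has area at most $Ck\delta/\abs\kappa$. We sum over the shells $k-1\le\abs{f_S}<k$ and use \eqref{disc} and \eqref{aM}, getting
\beq\label{inner}
\int\chi_{\cG\cap\mathcal P(E)}\prod_{x\in S}p_1(f_x)\di u_0\di u_j\,\P(\mathrm dZ_S)\le\frac C{\abs\kappa}\pa{a\,\Xi\,(1+\abs{q_S})}^{\frac12}.
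\eeq

\emph{Step 4: integration over $q_S$.} Let $\Sigma$ be the Schur complement of $H_{\Lambda'}$ in $H$, and $\Sigma^\circ$ its principal submatrix on $S^\circ:=S\setminus\set0$. The matrix $\Sigma-q_S$ depends only on the outer coordinates. We have
\[
\Sigma\psi_S=a\delta_0 \qtx{and} \det H=a\det\Sigma^\circ\det H_{\Lambda'}.
\]
The first equation determines $q_S$ from $(a,g_{S^\circ})$, and shows that $\psi_y\di q_y=-(\Sigma^\circ\mathrm d\psi)_y$ for $y\in S^\circ$. Therefore
\[
\mathrm dq_S=\det\Sigma^\circ\prod_{y\in S^\circ}(3g_y)^{-1}\di a\di g_{S^\circ}.
\]
Hadamard's inequality gives $\det\Sigma^\circ\le\prod_{y\in S^\circ}(2d+q_y)$. Moreover $(2d+q_y)\psi_y\ge\psi_x$ whenever $x\sim y\ne0$, so $\psi_y\ge(2d+\abs{q_S})^{-2}$ on $S$. All these polynomial factors in $q_S$ are absorbed by $\prod_{x\in S}p_2(q_x)$. From \eqref{KR}, \eqref{aM} and \eqref{inner} we obtain
\[
\P\set{\mathcal P(E)}\le C\int\Xi^{\frac12}\pa{\int_0^{CE\Xi}a^{\frac32}\di a}\di\nu'\ \int_{[0,C]^{S^\circ}}\frac{\mathrm dg}{\abs\kappa}.
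\]
The variable $g_{-j}$ occurs only in the first component of $\kappa$, and $g_{2j}$ only in the second, each with coefficient one. Since $\abs\kappa^{-1}$ is locally integrable on $\R^2$, the last integral is finite. The lemma now follows from \eqref{Xi}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm}}

\begin{proof}[Proof of (i)]
Integrate out $u$ and $Z$ in \eqref{KR}. The resulting law of $q$ satisfies the hypotheses of Lemma~\ref{lemmass} with $\Lambda''=\Lambda'=\Lambda$, because $\prod_xp_1(\Delta u(x))$ is integrable on $\R^\Lambda/2\pi\Z\one$. This gives the first inequality in \eqref{decay}. The second is the usual decay of the massive Green's function.
\end{proof}

\begin{proof}[Proof of (ii)]
By \eqref{cut} and translation invariance,
\beq\label{cut2}
\E\scal{\delta_0,\chi_I(H)\delta_0}\le2\,\E\set{\scal{\delta_0,\chi_I(H)\delta_0}\chi_{\set{w_0\ge\frac1{2E}}}}.
\eeq
Fix all coordinates except $q_0$. By \eqref{a}, the density \eqref{KR} depends on $q_0$ through the factor $a\chi_\cG\,p_2(q_0)$, and $a\chi_\cG$ is nondecreasing. By \eqref{wpsi}, the cutoff in \eqref{cut2} means that $a\le2E\norm\psi_1$. Thus \eqref{sa} bounds the integral over $q_0$ by $\abs I\,\Theta$, where
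\[
\Theta:=\sup\set{a\chi_\cG\,p_2(q_0);\ a\le2E\norm\psi_1}.
\]
This is the factor that is independent of the coupling. It vanishes unless the cutoff is satisfied when $q_0$ is lowered to the bottom of its range.

We apply \eqref{mono} with $\delta=(E^{-1}+\abs{q_0})^{-1}$. Since $\delta\le E\le E\norm\psi_1$, we get
\[
\Theta\le C\int(E^{-1}+\abs{q_0})\,\chi_{\set{a\le3E\norm\psi_1}}\,a\chi_\cG\,p_2(q_0)\di q_0 .
\]
Integrating over the other coordinates, we find
\begin{align*}
\E\scal{\delta_0,\chi_I(H)\delta_0}&\le C\abs I\,\E\set{(E^{-1}+\abs{q_0})\chi_{\set{w_0\ge\frac1{3E}}}}\\
&\le C\abs I\pa{2E^{-1}\P\set{w_0\ge\tfrac1{3E}}+E^2\,\E\norm{V_0''}_\infty^3}.
\end{align*}
Lemma~\ref{lemtail} gives \eqref{upper}.
\end{proof}

\begin{proof}[Proof of (iii)]
By \eqref{KR}, \eqref{a} and \eqref{sa}, the measure $\E\scal{\delta_0,\chi_I(H)\delta_0}$ has the density
\beq\label{n}
n(E)=\int\big[a\chi_\cG\,p_2(q_0)\big]_{a=a(E)}\di\nu^\circ,
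\eeq
where $\nu^\circ$ is the following measure on the coordinates other than $q_0$:
\[
\mathrm d\nu^\circ:=\chi_{\set{H^\circ>0}}\det H^\circ\prod_xp_1(f_x)\di u\prod_{x\ne0}p_2(q_x)\di q_x\;\P(\mathrm dZ).
\]
We must show that $n(E)\ge cE^{3/2}$. To do so we remove the disorder from a box, and then refill the box so as to create a soft mode without changing the ground state by much.

We use small parameters $\tau,\eta$ and large parameters $r,J$. They are chosen in the order $\tau,\eta,r,J$, and $E_0,L_0$ are chosen last. The constants $C,c$ do not depend on these parameters. Constants denoted by $K$ may depend on $r$, but not on $J$, $E$ or $L$. We set $c_1:=-\frac d2r_2^{(4)}(0)=\frac{dm_6}{2m_4}$.

\emph{Step 1: a medium with a hole.} Let $B:=B_r$, and let $\widehat\cE$ be the energy with $V_x$ replaced by $0$ for $x\in B$. Let $\hat u$ be its minimizer, $\widehat H=-\Delta+\hat q$ the Hessian there, and $\widehat Q(v):=\widehat\cE(\hat u+v)-\widehat\cE(\hat u)$. On $B$ we have $\Delta\hat u=0$ and $\hat q=0$.

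Lemma~\ref{lemmass} gives $\E\{\widehat H^{-1}(x,y)\}\le(-\Delta+\mu\chi_{\Lambda\setminus B})^{-1}(x,y)$. The operator $-\Delta+\mu\chi_{\Lambda\setminus B}$ is bounded below by $K^{-1}$, so its inverse decays exponentially by the Combes--Thomas estimate. By the inequalities of Markov and Chebyshev, there is an event $\Omega$ of probability at least $\frac34$ on which
\begin{gather}
\widehat H^{-1}(x,y)\le K\scal x^{2d}\e^{-\abs{x-y}/K}\qtx{and}\norm{V_x}_{C^4}\le K\scal x\qtx{for all}x,y,\label{good1}\\
\sum_{x\in B_\rho}\osc V_x\le C\rho^d\qtx{for all}\rho=r,2r,4r,\dots.\label{good2}
\end{gather}

\emph{Step 2: refilling the hole.} We choose the following variables independently:
\begin{itemize}
\item $z_0$ uniform in $[-\eta,\eta]$;
\item for $x\in B\setminus\set0$, $z_x$ uniform in $[-\eta^2,\eta^2]$ and $\xi_x$ uniform in $[0,1]$;
\item for $x\in B$, $Z_x$ with its law conditioned on $\norm{Z_x}_{C^4}\le\eta^2$.
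\end{itemize}
The last condition has positive probability, since $Z_x$ is centered Gaussian. Outside $B$ we set $z=\xi=0$ and keep the coordinates $Z_x$ of $\hat u$. We define $u:=\hat u+z$ and, for $x\ne0$,
\beq\label{refill}
q_x:=\hat q_x+A\eps_x+\xi_x,\qtx{where}\eps_x:=\scal x^{-4d}+\chi_{B_{r+1}}(x)+J\chi_{\set{x\sim0}}.
\eeq
Let $\widehat\P$ be the law of the resulting coordinates.

This change of variables is injective and preserves Lebesgue measure. We have $\det H^\circ\ge\det\widehat H^\circ\ge\frac1{2d}\det\widehat H$ by \eqref{a}. On $\Omega$ we have $\sum_{x\notin B}\eps_x(\abs{\hat q_x}+\eps_x)\le K$. Moreover $\Delta u$ differs from $\Delta\hat u$ only on $B_{r+1}$, where both are bounded by $K$. Comparing $\nu^\circ$ with the Kac--Rice formula for $\widehat\cE$, we conclude that
\beq\label{compare}
\nu^\circ\ge c'\,\widehat\P\qtx{on}\Omega,
\eeq
where $c'>0$ depends on $\eta,r,J$ but not on $L$.

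Since $\widehat H>0$, testing \eqref{a} with $g=\delta_0$ gives $J\sum_{y\sim0}\psi_y^2\le2d$. The inverses of $H^\circ$ and of its principal submatrices are bounded entrywise by $\widehat H^{-1}$. Expressing $\psi$ through its values at the neighbors of $0$ and using \eqref{good1}, we get, on $\Omega$,
\beq\label{psismall}
\psi_x\le KJ^{-\frac12}\e^{-\abs x/K}\qtx{for}x\ne0 .
\eeq

In Steps 3 and 4 we prove that, on $\Omega$,
\beq\label{claim}
0<a\le\tfrac\eta2\ \text{ and }\ b^2<3c_1a\quad\Longrightarrow\quad(u,q,Z)\in\cG .
\eeq
Assume the left hand side. Then $H>0$, and $\abs{q_0+2d}\le\eta$ for $J$ large, by \eqref{a} and \eqref{psismall}.

\emph{Step 3: large displacements of the site $0$.} Given $v\in\R^\Lambda$, we write $v=2\pi n+\tilde v$, with $n$ integer valued and $\abs{\tilde v_x}\le\pi$. After a global shift we may assume $n_0=0$. We set
\[
t:=v_0\qtx{and}Y(v):=\widehat Q(v)+\sum_{x\ne0}\eps_x\tilde v_x^2 .
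\]
Let $h$ be equal to $v$ outside $B$ and harmonic in $B$. Then
\beq\label{harm}
\widehat Q(v)=\widehat Q(h)+\tfrac12\norm{\nabla(v-h)}^2\ge\tfrac12\norm{\nabla(v-h)}^2\ge\frac1{8d}\sum_{x\in B}\abs{\Delta v(x)}^2 .
\eeq
As $\Delta n$ is integer valued, it follows that
\beq\label{slips}
\sum_{x\in B}\abs{\Delta n(x)}\le\sum_{x\in B}\abs{\Delta n(x)}^2\le C\pa{Y(v)+t^2}.
\eeq
By \eqref{Q} and summation by parts,
\begin{align*}
Q(v)=\widehat Q(v)&+\sum_{x\ne0}(q_x-\hat q_x)r_2(\tilde v_x)+q_0r_2(t)+\sum_{x\in B}Z_x(\tilde v_x)\\
&+\sum_x\Delta z(x)\pa{r_1(\tilde v_x)-\tilde v_x}-2\pi\scal{z,\Delta n}.
\end{align*}
The last three terms are bounded in absolute value by $C\eta(Y(v)+t^2)$. Using \eqref{r2} and \eqref{refill}, we get
\beq\label{QY}
Q(v)\ge(1-C\eta)Y(v)-2d\,r_2(t)-C\eta t^2 .
\eeq
We take $\eta$ so small that $C\eta\le\frac12$.

We claim that $Q(v)\le0$ implies $\abs t\le\tau$. Indeed, in this case $Y(v)\le C$. Let $\phi$ be either $\hat u$ or $\hat u+v$, so that $\widehat\cE(\phi)\le\min\widehat\cE+C$. For $\rho=2^kr\le L/4$, let $\phi^\rho$ be equal to $\phi$ outside $B_\rho$ and harmonic in $B_\rho$. Comparing the energy of $\phi$ with those of $\phi^\rho$ and of $0$, and using \eqref{good2}, we obtain
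\[
\norm{\nabla(\phi-\phi^\rho)}^2=\norm{\nabla\phi}^2-\norm{\nabla\phi^\rho}^2\le C\rho^d\qtx{and}\norm{\nabla\phi}^2\le CL^d .
\]
Thus $\phi^\rho-\phi^{2\rho}$ is harmonic in $B_\rho$ and has Dirichlet energy at most $C\rho^d$. The same holds for $\phi^\rho$ itself at the largest scale. By the interior estimates for discrete harmonic functions, the second differences of these functions on $B_{\rho/2}$ are at most $C/\rho$. Summing over $\rho$, we see that the second differences of $h=(\hat u+v)^r-\hat u^r$ are at most $C/r$ on $B_{r/2}$.

In each coordinate direction, $\nabla h$ is therefore constant on $B_{\sqrt r}$ up to $Cr^{-1/2}$. On the other hand, by \eqref{harm} and $Y(v)\le C$, the sum of $\abs{\nabla(2\pi n-h)}^2$ over the edges inside $B$ is at most $C$. So in each direction there is an edge in $B_{\sqrt r}$ on which $\nabla h$ is within $Cr^{-d/4}$ of $2\pi\Z$. It follows that $h_y-h_0$ is within $Cr^{-1/4}$ of $2\pi\Z$ for all $y\sim0$.

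For these $y$ we also have $\abs{\tilde v_y}\le CJ^{-1/2}$. Hence $\abs{\nabla(v-h)}\ge\abs t-C(r^{-1/4}+J^{-1/2})$ on each of the $2d$ edges at $0$. Now \eqref{harm} and \eqref{QY} give
\[
0\ge Q(v)\ge d\,t^2-2d\,r_2(t)-C\pa{\eta+r^{-\frac14}+J^{-\frac12}}.
\]
By \eqref{r2}, this forces $\abs t\le\tau$ if $\eta$ is small and $r,J$ are large, as claimed.

\emph{Step 4: small displacements of the site $0$.} For $\abs t\le\tau$, let $W(t)$ be the minimum of $Q$ over $\set{v_0=t}$, and let $v$ be a minimizer. Since $Q(v)\le Q(t\delta_0)\le Ct^2$, \eqref{QY} gives $Y(v)\le Ct^2$. If $\tau$ is small, \eqref{slips} then shows that $\Delta n=0$ on $B$. Moreover,
\beq\label{apriori}
\abs{\tilde v_x}\le C\abs t\scal x^{2d}\ \text{ for all }x,\qquad\abs{\tilde v_y}\le CJ^{-\frac12}\abs t\ \text{ for }y\sim0 .
\eeq
At $x\ne0$ we have $\Delta v(x)=U_x'(\tilde v_x)-f_x$. We rewrite this as
\beq\label{EL}
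(H\tilde v)(x)=-R_x,\qtx{where}R_x:=U_x'(\tilde v_x)-f_x-q_x\tilde v_x-2\pi\Delta n(x).
\eeq

We write $O_*(t^k)$ for a quantity bounded by $K\scal x^K\abs t^k$. For $x\notin B$, the equation and \eqref{apriori} give $\Delta n(x)=O_*(t)$. Since $\Delta n(x)$ is an integer, $\abs{\Delta n(x)}\le\abs{\Delta n(x)}^3=O_*(t^3)$. Next, $\abs{U_x'''(0)}\le K\scal x$ for all $x$ by \eqref{U}. We also have $M_x\le K\scal x$, except at the neighbors of $0$, where $M_x\le CJ$. In both cases $M_x\abs{\tilde v_x}^3=O_*(t^3)$ by \eqref{apriori}. Thus
\[
R_x=\tfrac12U_x'''(0)\tilde v_x^2+O_*(t^3)=O_*(t^2).
\]
Off the origin, \eqref{EL} gives $\tilde v=t\psi-(H^\circ)^{-1}R$. By \eqref{good1} we get $\tilde v_x=t\psi_x+O_*(t^2)$, and hence
\beq\label{Rx}
R_x=\tfrac12U_x'''(0)\psi_x^2t^2+O_*(t^3).
\eeq

The function $W$ is the sum of a smooth function and a concave one, so it is Lipschitz. Wherever it is differentiable,
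\[
W'(t)=\frac{\partial Q}{\partial v_0}(v)=(H\tilde v)(0)+U_0'(t)-f_0-q_0t .
\]
Since $\scal{\psi,H\tilde v}=at$, we have $(H\tilde v)(0)=at+\sum_{x\ne0}\psi_xR_x$. By \eqref{psismall}, \eqref{Rx} and Taylor's formula for $U_0'$, there is $t'\in[-\tau,\tau]$ such that
\[
\abs{W'(t)-at-\tfrac12bt^2-\tfrac16U_0^{(4)}(t')t^3}\le KJ^{-\frac12}\abs t^3 .
\]
The function $U_0^{(4)}$ is within $C\eta$ of $-2d\,r_2^{(4)}$, whose value at $0$ is $4c_1$. So $U_0^{(4)}\ge2c_1$ on $[-\tau,\tau]$ if $\tau$ and $\eta$ are small. By \eqref{QY} we have $W(0)=0$. Integrating, we find for $J$ large
\[
W(t)\ge\tfrac a2t^2+\tfrac b6t^3+\tfrac{c_1}{24}t^4\qtx{for}\abs t\le\tau .
\]
This is positive for $t\ne0$, because $b^2<3c_1a$. For $t=0$ and $v\ne0$ we have $Q(v)\ge\frac12\widehat Q(v)>0$. Together with Step 3, this proves \eqref{claim}.

\emph{Step 5: conclusion.} The parameters $\tau,\eta,r,J$ are now fixed, with $\eta$ small and $J$ large enough for \eqref{bz} below. Fix $E\in]0,E_0]$. We first bound the second term in \eqref{aE}.

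Under $\widehat\P$, condition on all components of $q$ except $q_x$, where $x\ne0$. If $x\in B$, the density of $q_x$ is at most $1$. If $x\notin B$, the density of $\hat q_x$ is a nondecreasing function times $p_2$, so it is at most $C(1+\abs{\hat q_x})$ by \eqref{mono}; recall also that $\abs{\hat q_x}\le\norm{V_x''}_\infty$. A diagonal resolvent entry at $x$ has the form $(q_x-\lambda)^{-1}$, where $\lambda$ depends only on the other components. Treating the event $\abs{\hat q_x}>s^{1/2}$ separately, we obtain
\[
\widehat\P\set{\abs{(H_{\Lambda'}-E)^{-1}(x,x)}\ge s}\le Cs^{-\frac12}\qtx{for}x\in\Lambda'\subset\Lambda\setminus\set0,\ s\ge1 .
\]
The same bound holds for the off-diagonal entries of $G:=(H^\circ-E)^{-1}$, since
\[
G(x,y)^2=G(y,y)\pa{G(x,x)-(H_{\Lambda\setminus\set{0,y}}-E)^{-1}(x,x)}.
\]
Hence there is an event $\Omega_E\subset\Omega$, which does not depend on $z$ and has probability at least $\frac12$, on which $\abs{G(x,y)}\le C\scal x^{4d}\scal y^{4d}$ for all $x,y$. If $E_0$ is small, \eqref{aE} and \eqref{psismall} give
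\beq\label{aEbound}
\tfrac12E\le a(E)\le3E\le\tfrac\eta2\qtx{on}\Omega_E .
\eeq

Finally, $a(E)$ does not depend on $z_0$. By \eqref{b}, \eqref{slope} and \eqref{psismall}, $b$ is an affine function of $z_0$ with slope in $[d\gamma,2d\gamma]$, and
\beq\label{bz}
\abs{b-2d\gamma z_0}\le C\eta^2+KJ^{-\frac32}\le\tfrac12d\gamma\eta .
\eeq
Thus $b$ vanishes at a point of $[-\frac\eta2,\frac\eta2]$. For $E_0$ small, the set of $z_0\in[-\eta,\eta]$ with $b^2<3c_1a(E)$ therefore has length at least $c\sqrt E$. For these $z_0$ and $a=a(E)$, \eqref{claim} shows that $\chi_\cG=1$, and $p_2(q_0)\ge c$. Combining \eqref{n}, \eqref{compare} and \eqref{aEbound}, we get $n(E)\ge c\,c'E^{3/2}$. This proves \eqref{lower}.
\end{proof}

\end{document}
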